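# Zariski dense deformations of complex hyperbolic lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma<SU(n,1)$, $n\ge2$, be a cocompact lattice and $j:SU(n,1)\to G$ a homomorphism to a simple Lie group. A series of theorems, beginning with Goldman and Millson, shows for many $j$ that $j|_\Gamma$ can be deformed only through its centralizer. We show that this fails in general. We construct discrete, faithful, Zariski dense deformations of lattices of $SU(2,1)$ in $SO(4,4)$, $SL(3,\mathbb H)$ and $SL(6,\mathbb R)$, and of a lattice of $SU(3,1)$ in $E_{6(-26)}$ and $E_{6(6)}$. Consequently, both archimedean and $p$-adic superrigidity fail for faithful representations of complex hyperbolic lattices.

## 1. Introduction

Let $\Gamma<SU(n,1)$ be a cocompact lattice, $n\geq 2$, and let $j:SU(n,1)\to G$ be a homomorphism to a larger simple Lie group. Kim, Klingler and Pansu [KKP, §1.1] ask whether $j|_\Gamma$ has nontrivial deformations. One can sometimes multiply it by a representation into its centralizer, or form non-semisimple extensions. Neither operation gives a Zariski dense image. For real hyperbolic lattices, bending does [JM].

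For complex hyperbolic lattices, the previous results assert local rigidity up to the centralizer.

- Weil [We] treated $G=SU(n,1)$. Raghunathan [Ra] showed that only symmetric powers of the standard representation and of its dual contribute first-order deformations.
- Goldman and Millson [GM1] treated $G=SU(n+1,1)$. Corlette [Co] made their result global, and Koziarz and Maubon [KM] extended it to maximal representations in all classical Hermitian groups.
- Kim, Klingler and Pansu [KKP] treated the chain $SU(n,1)\subset Sp(n,1)\subset SU(2n,2)\subset SO(4n,4)$.
- Klingler [Kl] and Kim and Zhang [KZ] gave general sufficient conditions for local rigidity.

The standard failures of superrigidity, such as Mostow's surjection between two lattices and surjections onto surface groups, have infinite kernel. This has led to the question whether *faithful* Zariski dense unbounded representations are superrigid; see [Fi, §3] and [BMSU, §1.2]. To my knowledge, no Zariski dense deformation of a representation $j|_\Gamma$ was known.

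**Theorem A.** *In each case below there are a torsion-free cocompact lattice $\Gamma<SU(n,1)$ and a real-analytic path of representations $\rho_t:\Gamma\to G$, $0\le t<t_0$, with $\rho_0=j|_\Gamma$. The $\rho_t$ are pairwise non-conjugate, Anosov, discrete and faithful. For $t>0$ they are Zariski dense.*

| | $n$ | $G$ | $j$ |
|---|---|---|---|
| (a) | 2 | $SO(4,4)$ | the adjoint representation |
| (b) | 2 | $SL(3,\mathbb H)$ or $SL(6,\mathbb R)$ | $SU(2,1)\subset SL(3,\mathbb C)\subset G$ |
| (c) | 3 | $E_{6(-26)}$ or $E_{6(6)}$ | $\mathfrak{su}(3,1)\cong\mathfrak{so}^*(6)\subset\mathfrak{sl}(3,\mathbb H)\subset\operatorname{Lie}G$ |

*In (b), $\Gamma$ can be chosen either arithmetic of the simplest kind or non-arithmetic.*

In (a), $\rho_0$ is irreducible and has finite centralizer. In (b) with $G=SL(3,\mathbb H)$, it is the representation $\Gamma\to Sp(2,1)$ studied in [KKP]. Thus their theorem becomes false when $Sp(2,1)$ is enlarged to $SL(3,\mathbb H)$.

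**Corollary B.** *Let $\Gamma$ be as in (a), (b) or (c), and let $\mathbf G$ be the split adjoint group of type $D_4$, $A_5$ or $E_6$ respectively. For every prime $p$ there are a finite extension $k/\mathbb Q_p$ and a faithful, Zariski dense, unbounded representation $\Gamma\to\mathbf G(k)$.*

Baldi, Miller, Stover and Ullmo [BMSU, §1.2] ask whether every faithful linear representation of an arithmetic complex hyperbolic lattice of the simplest kind is "geodesically rich". They prove that an unbounded Zariski dense representation into an adjoint simple $p$-adic group is never rich. Corollary B therefore answers their question negatively.

The proof has two parts. Section 2 reduces the existence of a deformation to a *pointwise* quadratic identity between twisted symmetric differentials on the ball quotient. Sections 3–6 give explicit solutions of that identity. The constructions use special lattices, and the case $n\ge4$ remains open.

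## 2. A deformation criterion

### 2.1. Symmetric differentials

Let $V=\mathbb C^{n,1}$ with $n\ge2$, and let $\mathbb B\subset\mathbb P(V)$ be the ball of negative lines. Let $\Gamma<SU(n,1)$ be a torsion-free cocompact lattice. Put $X=\Gamma\backslash\mathbb B$, with Kähler form $\kappa$. By Borel density, $\Gamma$ and $SU(n,1)$ have the same invariant subspaces in any finite-dimensional $SU(n,1)$-module. Each such module defines a flat bundle on $X$, whose connection we denote by $D$.

Let $\mathcal L$ be the tautological line bundle, and let $N_z\subset V^*$ be the annihilator of $z\in\mathbb B$. Equivariantly,
$$N\cong\Omega^1\otimes\mathcal L^{-1},\qquad \mathcal L^{n+1}\cong K .$$
For $k\ge1$ set
$$\mathcal D_k=H^0(X,S^{k+1}\Omega^1\otimes\mathcal L^{-k}).$$
A section $f\in\mathcal D_k$ defines a holomorphic 1-form $\omega_f(v)=\iota_vf$ with values in $S^kN\subset S^kV^*$.

The following is the easy half of the Eichler–Shimura isomorphism of [KKP, Kl].

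**Lemma 1.** *The form $\omega_f$ is closed. It is exact only if $f=0$.*

*Proof.* Use linear coordinates $\xi_0,\dots,\xi_n$ on $V$ and the corresponding affine coordinates $z_i$ on $\mathbb B$. Then $N_z$ has basis $\eta_i=\xi_i-z_i\xi_0$, and $\omega_f=\sum_i\partial_{\eta_i}f(z;\eta)\,dz_i$. Hence
$$D\omega_f=\sum_{i,l}\big(\partial_{z_l}\partial_{\eta_i}f-\xi_0\,\partial_{\eta_l}\partial_{\eta_i}f\big)\,dz_l\wedge dz_i .$$
The second term vanishes by symmetry. So $D\omega_f$ is a $(2,0)$-form with values in $S^kN$, on which the flat Hermitian form $h$ is positive definite. Stokes' theorem gives $\int_X h(D\omega_f,D\omega_f)\,\kappa^{n-2}=0$, so $D\omega_f=0$. If $\omega_f$ is exact, then similarly $\int_Xh(\omega_f,\omega_f)\,\kappa^{n-1}=0$, so $f=0$. ∎

### 2.2. Hodge theory

Let $G$ be the group of real points of a connected, absolutely simple real algebraic group. Let $\mathfrak g$ be its complexified Lie algebra, $B$ the Killing form, and $x\mapsto\bar x$ the conjugation with respect to $\operatorname{Lie}G$. Fix a nontrivial homomorphism $j:SU(n,1)\to G$. Fix also a subalgebra
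$$\mathfrak h=\mathfrak{su}(n,1)\oplus\mathfrak z\subset\operatorname{Lie}G,$$
where $\mathfrak z$ commutes with $\mathfrak{su}(n,1)$ and $B$ is negative definite on $\mathfrak z$.

Let $T_z\in\mathfrak{sl}(V)$ act by $n/(n+1)$ on $z$ and by $-1/(n+1)$ on $z^\perp$. A form of bidegree $(r,s)$ with values in the $p$-eigenspace of $T_z$ is said to have *type* $(r+p,s-p)$. Up to a shift of indices, this makes the flat bundle of each irreducible module a polarized complex variation of Hodge structure.

Thus $D=D'+D''$, where $D'$ and $D''$ have types $(1,0)$ and $(0,1)$. On $\mathfrak g$-valued forms these operators are derivations of the bracket, and conjugation exchanges them. So $D^c=i(D''-D')$ is a real derivation.

We use two standard consequences of Deligne's Hodge theory with coefficients ([Zu, §2], [Si, §2]).

**(H1)** A $\mathfrak g$-valued form that is closed for both $D$ and $D^c$, and exact for one of them, is $DD^c$-exact.

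**(H2)** Let $\beta$ be a real closed $\mathfrak h$-valued 2-form of type $(1,1)$. If $\beta\wedge\kappa^{n-1}$ is exact and $\int_XB(\beta,\beta)\,\kappa^{n-2}=0$, then $\beta$ is exact.

Statement (H2) is the Hodge–Riemann relation for primitive classes in the real weight zero variation $\mathfrak h$, polarized by $-B$.

### 2.3. The criterion

**Theorem 2.** *Let $\mathfrak m=\bigoplus_sS^{k_s}V^*\subset\mathfrak g$ be a nonzero submodule, with all $k_s\ge1$. Let $f_s\in\mathcal D_{k_s}$ be nonzero sections, those of the same degree being linearly independent. Let $\omega=\bigoplus_s\omega_{f_s}$ be the resulting $\mathfrak m$-valued form. Assume:*

1. *$[\mathfrak m,\bar{\mathfrak m}]\subset\mathfrak h_{\mathbb C}$, and $\mathfrak m\oplus\bar{\mathfrak m}$ has a complement in $\mathfrak g$ that normalizes it;*
2. *$[\omega,\omega]=0$ pointwise;*
3. *$\int_XB([\zeta,\omega],\bar\omega)\,\kappa^{n-1}=0$ for all $\zeta\in\mathfrak z$.*

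*Then there is a path $\rho_t:\Gamma\to G$ with the properties stated in Theorem A.*

*Proof.* **Step 1: the form $\beta=[\omega,\bar\omega]$ is exact.** It is closed by Lemma 1. It is real because the bracket of 1-forms is symmetric, and it is $\mathfrak h$-valued by (1).

Since $n\geq2$, the module $S^kV^*\otimes S^lV$ contains a trivial or adjoint summand only if $k=l$. So only terms of equal degree contribute to $\beta$. Their $T_z$-eigenvalues cancel, and $\beta$ has type $(1,1)$.

By Poincaré duality, $H^{2n}(X,\mathfrak h)$ is dual to $H^0(X,\mathfrak h)=\mathfrak z$. Hence (3) says that $\beta\wedge\kappa^{n-1}$ is exact. Finally, invariance of $B$, the Jacobi identity and (2) give
$$B(\beta,\beta)=B(\bar\omega,[\omega,[\omega,\bar\omega]])=\tfrac12B(\bar\omega,[[\omega,\omega],\bar\omega])=0 .$$
Now apply (H2).

**Step 2: integration.** This is the formality argument of [GM2, Si]. Put $a_1=\omega+\bar\omega$. Each $\omega_{f_s}$ is closed and of pure type, so $Da_1=D^ca_1=0$. We construct real $D^c$-exact 1-forms $a_r$, $r\ge2$, with
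$$Da_r=-R_r,\qquad R_r=\tfrac12\sum_{i+l=r}[a_i,a_l].$$
The form $R_2=\beta$ is $D$-exact and $D^c$-closed. For $r\ge3$, the preceding equations and the Jacobi identity give $DR_r=0$. Moreover $R_r$ is $D^c$-exact, because each term is the bracket of a $D^c$-exact form with a $D^c$-closed form. In both cases (H1) gives $R_r=-DD^cb_r$, with $b_r$ real after taking real parts. Set $a_r=D^cb_r$.

The formal connection $D+\sum t^ra_r$ is flat. Its holonomy is an $\mathbb R[[t]]$-point of $\operatorname{Hom}(\Gamma,G)$. By Artin's approximation theorem [Ar], there is a real-analytic path $\rho_t$ agreeing with it modulo $t^2$. Its tangent class in $H^1(\Gamma,\mathfrak g)$ is $[a_1]$, up to sign.

**Step 3: discreteness.** The restriction to a cocompact lattice of a nontrivial homomorphism from a rank one simple group is Anosov. The Anosov condition is open, and it implies discrete image and finite kernel [GW, §§4–5]. As $\Gamma$ is torsion-free, $\rho_t$ is discrete and faithful for small $t$.

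**Step 4: Zariski density.** We first observe:

> (∗) An equivariant linear map $\pi$ from $\mathfrak g$ to a finite-dimensional module that kills the class $[a_1]$ vanishes on $\mathfrak m\oplus\bar{\mathfrak m}$.

Indeed, if $\pi(\mathfrak m)\ne0$, compose $\pi$ with a projection onto a summand $S^kV^*$ of $\pi(\mathfrak m)$. The composite kills $\bar{\mathfrak m}$, since $n\ge2$. It sends $a_1$ to $\omega_f$, where $f$ is a nontrivial linear combination of the $f_s$ of degree $k$. This contradicts Lemma 1. The conjugate argument applies to $\bar{\mathfrak m}$.

We claim that $\operatorname{Ad}\rho_t$ is irreducible on $\mathfrak g$ for all small $t\neq0$. Otherwise there are nonzero $t_i\to0$ and proper nonzero $\rho_{t_i}$-invariant subspaces $U_i$ converging to a submodule $U$. Choose an invariant complement $U'$. For large $i$, the space $U_i$ is the graph of a map $u_i:U\to U'$, and $u_i\to0$.

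For $\gamma\in\Gamma$, write $\operatorname{Ad}\rho_t(\gamma)=\begin{pmatrix}P_t&Q_t\\ C_t&S_t\end{pmatrix}$ on $U\oplus U'$, so that $Q_0=C_0=0$. Invariance of the graph means
$$C_{t_i}+S_{t_i}u_i=u_iP_{t_i}+u_iQ_{t_i}u_i .$$
Dividing by $t_i$ gives
$$\dot C_0P_0^{-1}=\lim_i\ \big(u_i-S_0u_iP_0^{-1}\big)/t_i .$$
The left side is the image of the tangent cocycle under
$$\pi:\mathfrak g\to\operatorname{Hom}(U,\mathfrak g/U),\qquad x\mapsto\operatorname{ad}x .$$
The right side is a limit of coboundaries. These form a finite-dimensional vector space, so the limit is a coboundary.

By (∗), $\mathfrak m\oplus\bar{\mathfrak m}$ normalizes $U$. By (1), the subalgebra it generates is an ideal, hence equals $\mathfrak g$. Thus $U$ is a proper nonzero ideal. This contradiction proves the claim.

The complexified Lie algebra of the Zariski closure of the infinite group $\rho_t(\Gamma)$ is a nonzero invariant subspace. It therefore equals $\mathfrak g$.

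**Step 5: non-conjugacy.** The representation $\operatorname{Ad}\rho_0$ is semisimple and reducible, so its character differs from that of $\operatorname{Ad}\rho_t$. Hence some analytic function
$$\tau(t)=\operatorname{tr}\operatorname{Ad}\rho_t(\gamma)\tag{2.1}$$
is nonconstant. It is strictly monotone on an interval $[0,t_0)$. ∎

We will check (2) by weights. At a point, trivialize $\mathcal L$ and choose a basis $x_1,\dots,x_n$ of $N_z$. The components of $\omega_f$ are then the polynomials $\partial f/\partial x_i$. Write $S^\lambda$ for the Schur functor of a partition $\lambda$.

> **(W)** Let $|\lambda|=k+l$. An equivariant map $S^kV^*\otimes S^lV^*\to S^\lambda V^*$ kills a tensor product of monomials $p\otimes q$ if some variable has exponent greater than $\lambda_1$ in $pq$.

This holds because the weight of $p\otimes q$ does not occur in $S^\lambda V^*$.

## 3. Case (a): the adjoint representation

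### 3.1. The Lie algebra

The Killing form of $\mathfrak{su}(2,1)$ has signature $(4,4)$, and
$$\mathfrak g=\Lambda^2\mathfrak{sl}(V)=\mathfrak{sl}(V)\oplus S^3V^*\oplus S^3V .$$
Take $\mathfrak z=0$ and $\mathfrak m=S^3V^*$. The irreducible summands of $S^3V^*\otimes S^3V$ have dimensions $1,8,27,64$, which gives (1). Condition (3) is empty.

We have $\Lambda^2\mathfrak m=S^{(5,1)}V^*\oplus S^{(3,3)}V^*$, and the first summand has dimension 35. So $[\mathfrak m,\mathfrak m]\subset S^{(3,3)}V^*=S^3V$.

For $f=x_1^4+x_1x_2^3$, observation (W) gives
$$[\partial_1f,\partial_2f]=[4x_1^3+x_2^3,\ 3x_1x_2^2]=0 .$$
It therefore suffices to find a ball quotient and a nonzero $f\in\mathcal D_3=H^0(S^4\Omega^1\otimes K^{-1})$ that has this normal form at a general point.

### 3.2. The surface

We use Hirzebruch's configuration of elliptic curves [Hi, BHH], and verify the required properties directly.

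Let $\zeta=e^{\pi i/3}$ and $E=\mathbb C/\mathbb Z[\zeta]$. On $E^2$ consider the homomorphisms to $E$
$$\ell_1=u,\qquad\ell_2=v,\qquad\ell_3=u-v,\qquad\ell_4=u-\zeta v .$$
Any two of them define an automorphism of $E^2$. Each divisor $C_i=\ell_i^{-1}(E[3])$ consists of nine disjoint elliptic curves. Any two of these divisors meet transversally, exactly in the 81 points of $E^2[3]$.

Let $Y$ be the blow-up of these points, $F$ the sum of the exceptional curves, and $\tilde C_i=C_i-F$ the strict transforms. Choose a function $\psi$ on $E$ with divisor $E[3]-9\cdot(0)$. Let $\pi:X\to Y$ be the normalization of $Y$ in the field obtained by adjoining cube roots of the four functions $\psi\circ\ell_i$. Their valuations along the $C_i$ show that $\deg\pi=81$.

The branch locus is $F+\sum\tilde C_i$. At a crossing $\{s=t=0\}$, the four functions are $st,t,t,t$, up to order, units and cubes. So the cover is locally given by $(s^{1/3},t^{1/3})$. Thus $X$ is smooth, all ramification indices are 3, and numerically
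$$K_X=\pi^*L,\qquad L=\tfrac23\sum C_i-F=\tfrac23\sum\tilde C_i+\tfrac53F .$$
It follows that
$$K_X^2=81\left(\tfrac49\cdot12\cdot81-81\right)=\tfrac{13}3\cdot81^2 .$$

The divisor $L$ has degree 1 on each exceptional curve and degree $\frac23\cdot27-9=9$ on each component of $\tilde C_i$. Every other curve meets the branch locus, because $\sum C_i$ is ample on $E^2$. So $K_X$ is ample by Nakai's criterion.

The branch locus has $4\cdot81$ nodes. Its smooth part has Euler number $-6\cdot81$, and its complement has Euler number $3\cdot81$. Therefore
$$c_2(X)=81^2\left(3-\tfrac63+\tfrac49\right)=\tfrac{13}9\cdot81^2 .$$
Thus $K_X^2=3c_2(X)$, and Yau's theorem [Ya] shows that $X$ is a ball quotient.

### 3.3. The differential

Let $f$ be the pullback to $X$ of
$$\frac{du\cdot dv\cdot(du-dv)\cdot(du-\zeta\,dv)}{du\wedge dv}.$$
This is a meromorphic section of $S^4\Omega^1\otimes K^{-1}$, holomorphic away from the ramification divisor.

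- Above $\tilde C_i$, locally $\ell_i=w^3+\text{const}$. The numerator is divisible by $w^2$, and the denominator vanishes to order exactly 2.
- Above $F$, locally $(u,v)=(w^3,w^3\eta)+\text{const}$. The numerator is divisible by $w^8$, and the denominator vanishes to order exactly 5.

Hence $f$ is holomorphic.

The roots of the quartic are $\infty$ and the vertices $0,1,\zeta$ of an equilateral triangle. It is therefore linearly equivalent to $x_1(x_1^3+x_2^3)$. Pass to a finite cover of $X$ defined by a torsion-free lattice in $SU(2,1)$. Theorem 2 now proves (a). ∎

## 4. Differentials on Deligne–Mostow quotients

We recall the theorem of Deligne and Mostow [DM], with Mostow's half-integral extension [Mo].

Let $\mu_1,\dots,\mu_{n+3}\in(0,1)$ be rational numbers with sum 2, no subset of which has sum 1. Let $M$ be the moduli space of $n+3$ distinct labelled points of $\mathbb P^1$. Let $\overline M$ be its compactification in which points of total weight less than 1 may coincide. It has a boundary divisor $\delta_{il}$ for each pair with $\mu_i+\mu_l<1$. For such a pair put
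$$m_{il}=(1-\mu_i-\mu_l)^{-1}.$$

Let $\Sigma$ be the symmetric group on a possibly empty set of indices of equal weight. Assume that every $m_{il}$ is an integer, except that half-integers are allowed when $(il)\in\Sigma$. Then
$$\overline M/\Sigma\cong\Lambda\backslash\mathbb B$$
for a cocompact lattice $\Lambda<SU(n,1)$. The quotient map from $\mathbb B$ has the following local form.

- Over $M/\Sigma$, it lifts locally to a biholomorphism onto an open subset of $M$.
- Over a general point of $\delta_{il}=\{\epsilon=0\}$, with local coordinates $(\epsilon,\eta)$, it is given by $\epsilon=w^{m_{il}}$, where $(w,\eta)$ are coordinates on $\mathbb B$. In the half-integral case one chooses coordinates in which $(il)$ acts by $(\epsilon,\eta)\mapsto(-\epsilon,\eta)$.

We call the coordinates $(w,\eta)$ *boundary charts*. On the ball, $K^{-k/(n+1)}$ means $\mathcal L^{-k}$.

**Lemma 3.** *Let $f$ be a multivalued holomorphic section of $S^{k+1}\Omega^1\otimes K^{-k/(n+1)}$ on $M$, with finitely many branches. Suppose that every branch is holomorphic in the boundary charts. Then each local pullback of a branch extends to a holomorphic section on $\mathbb B$, invariant under a torsion-free subgroup of finite index in $\Lambda$.*

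*Proof.* Take all local pullbacks of all branches, including their multiples by $(n+1)$-st roots of unity. They form a $\Lambda$-invariant family with finitely many germs at each point. By hypothesis, these germs continue along all paths in the complement of an analytic subset of $\mathbb B$ of codimension at least 2.

That complement is simply connected, so the germs define single-valued sections. These extend to $\mathbb B$ by Hartogs' theorem. The group $\Lambda$ permutes the resulting finite set of sections. Apply Selberg's lemma to the kernel of this action. ∎

## 5. Case (b): $SL(3,\mathbb H)$ and $SL(6,\mathbb R)$

### 5.1. The Lie algebra

Here $\mathfrak g=\mathfrak{sl}(V\oplus V^*)$. Take $\mathfrak h=\mathfrak u(2,1)$, so that $\mathfrak h_{\mathbb C}=\{\operatorname{diag}(a,-a^t)\}$. Denote the off-diagonal blocks by $b:V^*\to V$ and $c:V\to V^*$, and set
$$\mathfrak m=\{c\text{ symmetric},\ b\text{ skew}\}=S^2V^*\oplus\Lambda^2V\cong S^2V^*\oplus V^* .$$
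Then $\bar{\mathfrak m}=\{c\text{ skew},\ b\text{ symmetric}\}$. The block-diagonal subalgebra is a complement normalizing $\mathfrak m\oplus\bar{\mathfrak m}$.

We have $[b,c]=\operatorname{diag}(bc,-cb)$. If $b$ and $c$ are both symmetric or both skew, this lies in $\mathfrak h_{\mathbb C}$, which proves (1). If one is symmetric and the other skew, it lies in
$$\{\operatorname{diag}(a,a^t):\operatorname{tr}a=0\}\cong S^{(2,1)}V^* .$$

Suppose that $f\in\mathcal D_2$ and $g\in\mathcal D_1$ are nonzero, and that at a general point, in a suitable basis,
$$f\in\langle x_1^3,x_2^3\rangle,\qquad g\in\langle x_1x_2\rangle.\tag{5.1}$$
Put $\omega=\omega_f+\omega_g$. Then $[\omega,\omega]$ is a combination of $[x_1^2,x_1]$ and $[x_2^2,x_2]$. Both vanish by (W), which proves (2).

For (3), identify $V^*$ with $\bar V$ using $J=\operatorname{diag}(-1,1,1)$. The two blocks become $b'=bJ$ and $c'=Jc$. The real form consists of the traceless matrices
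$$\begin{pmatrix}a&\varepsilon\bar c'\\ c'&\bar a\end{pmatrix},$$
with $\varepsilon=-1$ for $SL(3,\mathbb H)$ and $\varepsilon=1$ for $SL(6,\mathbb R)$. Hence, if $x$ has a single nonzero block $d\in\{b',c'\}$, then $\operatorname{tr}(x\bar x)=\varepsilon\operatorname{tr}(d\bar d)$.

At $z=[e_0]$, an element $c\in S^2N_z$ is symmetric and supported on the indices $1,2$. An element $b\in N_z=e_0\wedge V$ is skew and supported in row and column $0$. In both cases $d$ is symmetric, so
$$\operatorname{tr}(x\bar x)=\varepsilon\sum|d_{il}|^2 .$$
Thus $B(x,\bar x)$ is definite, of the *same* sign, on the spaces where $\omega_f$ and $\omega_g$ take their values.

On the other hand, the generator $\operatorname{diag}(i,-i)$ of $\mathfrak z$ acts on these two summands with *opposite* eigenvalues $-2i$ and $2i$. There are no cross terms in (3), because the summands are not isomorphic. So (3) holds after multiplying $f$ by a suitable positive number.

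For $\varepsilon=-1$, the contribution of $f$ alone to (3) is the obstruction found in [KKP]. The section $g$ cancels it.

### 5.2. The differentials

Place weights $\mu_1,\mu_2,\mu_3$ at fixed points $a_1,a_2,a_3\in\mathbb C$, and weight $\mu$ at each of two moving points $x,y$. Take $\Sigma$ trivial and
$$(\mu_1,\mu_2,\mu_3,\mu,\mu)=\tfrac15(2,2,2,2,2)\quad\text{or}\quad\tfrac1{12}(6,5,5,4,4).$$
The first lattice is arithmetic, defined by a Hermitian form over $\mathbb Q(e^{2\pi i/5})$. The second is non-arithmetic [DM, §§12, 14].

In both cases $\overline M$ is $\mathbb P^1\times\mathbb P^1$ blown up at the three points $(a_i,a_i)$. Denote the integers $m_{il}$ by $p_i$ along $x=a_i$ and $y=a_i$, by $m$ along $x=y$, and by $e_i$ along the exceptional curves. Thus $1/e_i=\mu_i+2\mu-1$. Put $r_i=2\mu e_i$.

| weights | $p_i$ | $m$ | $e_i$ | $r_i$ |
|---|---|---|---|---|
| $(2,2,2,2,2)/5$ | $5,5,5$ | $5$ | $5,5,5$ | $4,4,4$ |
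| $(6,5,5,4,4)/12$ | $6,4,4$ | $3$ | $6,12,12$ | $4,8,8$ |

Set
$$P(t)=\prod_i(t-a_i),\qquad R=\prod_i\big((x-a_i)(y-a_i)\big)^{\mu_i+\mu},$$
$$U=(x-y)^{2\mu},\qquad\nu=\frac{dx\wedge dy}{RU},$$
and define
$$f=\frac1U\left(\frac{dx^3}{P(x)^2}-\frac{dy^3}{P(y)^2}\right)\nu^{-2/3},\qquad g=\frac{dx\,dy}{R}\,\nu^{-1/3}.$$
These tensors have finitely many branches and satisfy (5.1). We check holomorphy. By symmetry between $x$ and $y$, there are four cases.

- **Along $x=\infty$**, which is not a boundary divisor. In the coordinate $1/x$, the orders of $dx,R,U,\nu$ are $-2,\ -2-\mu,\ -2\mu,\ 3\mu$. Hence $f$ and $g$ have order 0.

- **Along $x-a_i=w^{p_i}$.** Both $dx$ and $R$ have order $p_i-1$. So $\nu$ is a unit and $g$ is holomorphic. The tensor $dx^3/P(x)^2$ has order $p_i-3\ge0$, so $f$ is holomorphic.

- **Along $x-y=w^m$.** Here $U=w^{m-1}$, so $\nu$ is a unit and $g$ is holomorphic. The expression in parentheses in $f$ lies in the ideal generated by $x-y$ and $d(x-y)$. It is divisible by $w^{m-1}$, so $f$ is holomorphic.

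- **Along an exceptional curve.** Write $e=e_i$, $r=r_i$, $x-a_i=w^e$ and $y-a_i=w^e\eta$. The orders of $U$, $R$ and $dx\wedge dy$ are $r$, $2e+2-r$ and $2e-1$. So $\nu$ has order $-3$. Since $dx$ and $dy$ are divisible by $w^{e-1}$, the tensors $f$ and $g$ are holomorphic multiples of $w^{e-r-1}$ and $w^{r-3}$ respectively. By the table, both exponents are nonnegative integers.

Lemma 3 gives $f\in\mathcal D_2$ and $g\in\mathcal D_1$ for a common torsion-free subgroup of finite index. Theorem 2 proves (b). ∎

## 6. Case (c): $E_6$

### 6.1. The Lie algebra

Both $\mathfrak e_{6(-26)}$ and $\mathfrak e_{6(6)}$ contain the symmetric subalgebra $\mathfrak{sl}(3,\mathbb H)\oplus\mathfrak{su}(2)$ [Be]. The complexified decomposition is
$$\mathfrak g=\mathfrak{sl}(W)\oplus\mathfrak{sl}_2\oplus(\Lambda^3W\otimes\mathbb C^2),\qquad\dim W=6 .$$
On restriction to $\mathfrak{su}(3,1)\cong\mathfrak{so}^*(6)$ we have $W=\Lambda^2V$, and so
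$$\mathfrak g=\mathfrak{sl}(V)\oplus S^{(2,2)}V^*\oplus\mathfrak{sl}_2\oplus(S^2V^*\otimes\mathbb C^2)\oplus(S^2V\otimes\mathbb C^2).$$
Take $\mathfrak z=\mathfrak{su}(2)$ and $\mathfrak m=S^2V^*\otimes\mathbb C^2$. The irreducible summands of $S^2V^*\otimes S^2V$ have dimensions $1,15,84$. This gives (1), with complement $\mathfrak{sl}(W)\oplus\mathfrak{sl}_2$.

Let $f_1,f_2\in\mathcal D_2$ be $L^2$-orthonormal, and let $e_1,e_2$ be a unitary basis of $\mathbb C^2$. Put
$$\omega=\omega_{f_1}\otimes e_1+\omega_{f_2}\otimes e_2 .$$
By Schur's lemma, the form $B(x,\bar y)$ on $\mathfrak m$ is a multiple of the tensor product of the standard Hermitian forms. The integral in (3) is therefore a constant times $\operatorname{tr}\zeta=0$.

The only summand of $S^2V^*\otimes S^2V^*$ that occurs in $\mathfrak g$ is $S^{(2,2)}V^*$, on which $\mathfrak{sl}_2$ acts trivially. Hence
$$[p\otimes e_i,\ q\otimes e_l]=\det(e_i,e_l)\,p*q$$
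for a symmetric equivariant product $*$ with values in $S^{(2,2)}V^*$. Condition (2) becomes
$$\partial_if_1*\partial_lf_2-\partial_if_2*\partial_lf_1=0\qquad(i\neq l).\tag{6.1}$$

By (W), this holds for $f_1=x_1^3+x_2^3+x_3^3$ and $f_2=x_1x_2x_3$. The left side is bilinear and alternating in $(f_1,f_2)$. So (6.1) holds for any two members of the Hesse pencil spanned by these cubics.

Every smooth ternary cubic belongs to this pencil in suitable coordinates, and so does its Hessian. By continuity, (6.1) holds whenever $f_1$ and $f_2$ lie in the span of a cubic and its Hessian. It remains to construct two linearly independent sections of $\mathcal D_2$ with this pointwise property.

### 6.2. The differentials

Place weight $3/10$ at each of $z_1,\dots,z_4$, weight $2/10$ at $0$, and weight $6/10$ at $\infty$. Take $\Sigma=S_4$. No subset has weight 1, and the numbers $m_{il}$ are:

| colliding pair | $z_i,z_l$ | $z_i,0$ | $z_i,\infty$ | $0,\infty$ |
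|---|---|---|---|---|
| $m_{il}$ | $5/2$ | $2$ | $10$ | $5$ |

So Section 4 gives a cocompact lattice in $SU(3,1)$.

Write $z_i=y_i^2$, with $[y]\in\mathbb P^3$. Let $\nu$ be the contraction of $dy_1\wedge\dots\wedge dy_4$ with the Euler field, and set
$$A=\det\big(1,\ y_i^2,\ y_i\,dy_i,\ dy_i^2\big)_{i=1,\dots,4}.$$
(This is the classical cubic line complex associated with desmic tetrahedra.) Column operations show that $A$ is unchanged under $dy\mapsto dy+ty$. So $A$ is a section of $S^3\Omega^1(6)$ on $\mathbb P^3$, while $\nu$ trivializes $K(4)$.

Let $H$ be the Hessian determinant of the cubic form $A$, computed in a coframe with exterior product $\nu$. Multiplying $\nu$ by $c$ multiplies $H$ by $c^{-2}$, so $H$ is a section of $S^3\Omega^1(10)$. Both $A$ and $H$ are alternating under $S_4$ and invariant under sign changes of the $y_i$.

Next put
$$q_1=(z_1-z_2)(z_3-z_4),\quad q_2=(z_1-z_3)(z_4-z_2),\quad q_3=(z_1-z_4)(z_2-z_3),$$
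and $\Delta=q_1q_2q_3$. Then $q_1+q_2+q_3=0$. The group $S_4$ acts on this plane by signed permutations. In particular, $\sigma=(12)$ acts by $(q_1,q_2,q_3)\mapsto(-q_1,-q_3,-q_2)$.

Define an $S_4$-invariant vector field $\vartheta$ on the plane by
$$\vartheta q_1=q_1(q_3-q_2),\qquad\vartheta q_2=q_2(q_1-q_3),\qquad\vartheta q_3=q_3(q_2-q_1).$$
On the line $q_1=0$ it equals $-q_3$ times the Euler field.

Let $\mathcal U$ be the two-dimensional space of multivalued functions
$$\ell=q_3^{1/10}\,u(-q_1/q_3),$$
where $u$ solves the hypergeometric equation with parameters $(-\frac1{10},\frac3{10};\frac35)$. Its three exponent differences all equal $2/5$. This is an icosahedral case of Schwarz's list [Sc], so every $\ell$ is algebraic.

Near a nonzero point of any of the lines $q_i=0$, the space $\mathcal U$ has a basis
$$h_0,\qquad q_i^{2/5}h_1,\tag{6.2}$$
with $h_0,h_1$ holomorphic and nonvanishing. A second-order Fuchsian equation with three singular points is determined by its exponents, so $\mathcal U$ is $S_4$-invariant. For $i=1$, the reflection $\sigma$ therefore multiplies $h_0$ and $h_1$ by constants. It fixes the line $q_1=0$ pointwise, so both constants are 1.

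For $\ell\in\mathcal U$ define
$$f_\ell=\Delta^{-7/10}\,\big(\ell\,H+80\,(\vartheta\ell)\,A\big)\,\nu^{-1/2}.$$
Both terms have degree $-\frac{42}5+\frac{52}5-2=0$ in $y$. Thus $f_\ell$ is a section of $S^3\Omega^1\otimes K^{-1/2}$ with finitely many branches, holomorphic on $\mathbb P^3\setminus\{\Delta=0\}$. The family of all $f_\ell$ is preserved by permutations and sign changes of the $y_i$.

### 6.3. Holomorphy along the boundary

**The divisors $z_i=0$.** The boundary coordinate is $w=y_i$, and $\Delta\ne0$ at a general point. So there is nothing to check.

**The divisors $z_i=z_l$.** By symmetry we may use the chart
$$y=(1+\alpha,\ 1-\alpha,\ y_3,\ y_4),\qquad\alpha=w^{5/2}.$$
Here $\sigma$ acts by $\alpha\mapsto-\alpha$, and $\nu=-2\,d\alpha\wedge dy_3\wedge dy_4$. Put $a=y_3^2-1$ and $b=y_4^2-1$. At points with $\alpha=0$ we have $q_3=ab$, and expanding the determinant gives
$$A=2\,d\alpha\,\big((b-a)\,d\alpha^2-b\,dy_3^2+a\,dy_4^2\big).$$
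The Hessian determinant of $C=x_1(rx_1^2+sx_2^2+tx_3^2)$ is $-8st\,C+32rst\,x_1^3$. Including the factor $1/4$ coming from $\nu$, we obtain
$$H-8ab\,A=64\,ab(a-b)\,d\alpha^3\qquad\text{at }\alpha=0.\tag{6.3}$$

Since $A$ and $H$ are odd under $\sigma$, they involve only monomials $\alpha^r\,d\alpha^s$ with $r+s$ odd. Such a monomial has order $(5r+3s)/2\in\frac32+\mathbb Z_{\ge0}$ in $w$. The order is $\frac32$ only for $(r,s)=(0,1)$. By (6.3), the tensors
$$w^{-3/2}A\qquad\text{and}\qquad w^{-5/2}(H-8ab\,A)$$
are therefore holomorphic in the boundary chart.

We have $q_1=4\alpha(y_3^2-y_4^2)$, and holomorphic $\sigma$-invariant functions are holomorphic in $\alpha^2=w^5$. By (6.2) and the invariance of $\vartheta$, both $\ell$ and $\vartheta\ell$ are holomorphic in $(w,y_3,y_4)$.

Only the $h_0$ term contributes at $w=0$. There, homogeneity gives $\vartheta\ell=-\frac1{10}ab\,\ell$. So $8ab\,\ell+80\,\vartheta\ell$ is divisible by $w$. It follows that
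$$\ell H+80(\vartheta\ell)A=\ell\,(H-8ab\,A)+(8ab\,\ell+80\,\vartheta\ell)\,A$$
is $w^{5/2}$ times a holomorphic tensor.

Finally, $\Delta/\alpha$ is a $\sigma$-invariant unit. Hence $\Delta^{-7/10}\nu^{-1/2}$ is a holomorphic unit times $w^{-7/4-3/4}=w^{-5/2}$. Thus $f_\ell$ is holomorphic.

**The remaining divisors.** In the chart $y_1=1$,
$$A=\det\big(y_i^2-1,\ y_i\,dy_i,\ dy_i^2\big)_{i=2,3,4},\qquad\nu=dy_2\wedge dy_3\wedge dy_4 .$$
The collision of $z_1$ with $\infty$ corresponds to blowing up the point $o=(0,0,0)$. The collision of the marked points $0$ and $\infty$ corresponds to blowing up $o=(1,1,1)$. In both cases the boundary chart is
$$(y_2,y_3,y_4)=o+\epsilon\,(1,\eta_1,\eta_2),\qquad\epsilon=w^5 .$$
In the first case this is because the divisor in $\overline M$ has local equation $z_2=\epsilon^2=w^{10}$.

Use the logarithmic coframe $(d\epsilon/\epsilon,d\eta_1,d\eta_2)$. The three columns of $A$ are divisible by $1,\epsilon^2,\epsilon^2$ in the first case, and by $\epsilon,\epsilon,\epsilon^2$ in the second. So $A$ is divisible by $\epsilon^4$. The form $\nu$ is $\epsilon^3$ times the logarithmic volume form, so $H$ is divisible by $\epsilon^{12-6}=\epsilon^6$.

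At a general point, each $q_i$ is $\epsilon^2$ times a unit. Therefore $\ell$, $\vartheta\ell$ and $\Delta^{-7/10}$ are holomorphic multiples of $\epsilon^{1/5}$, $\epsilon^{11/5}$ and $\epsilon^{-21/5}$ respectively. Hence
$$f_\ell=\epsilon^2\,C\,\nu^{-1/2},$$
where $C$ is a cubic form with holomorphic coefficients in the logarithmic coframe.

In the boundary chart, $\epsilon^2=w^{10}$, the form $C$ has a pole of order at most 3, and $\nu$ vanishes to order 14. Since $10-3-7=0$, the section $f_\ell$ is holomorphic.

### 6.4. Conclusion

By (6.3), $A$ and $H$ are linearly independent at a general point. So, after fixing local branches, the linear map $\ell\mapsto f_\ell$ is injective.

Lemma 3 now gives a torsion-free cocompact lattice $\Gamma<SU(3,1)$ and a two-dimensional subspace of $\mathcal D_2$. On an open set, its members lie pointwise in the span of a cubic and its Hessian. An orthonormal basis satisfies (6.1) on that open set, hence everywhere. Theorem 2 proves (c), and completes the proof of Theorem A. ∎

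## 7. Proof of Corollary B

The function $\tau$ in (2.1) is continuous and nonconstant. Choose a small $t>0$ for which $\tau(t)$ is transcendental. Since $\Gamma$ is torsion-free, the induced representation $\Gamma\to\mathbf G(\mathbb C)$ in the adjoint group is still faithful. Its image lies in $\mathbf G(F)$ for a finitely generated field $F$.

Extend $\tau(t)$ to a transcendence basis of $F$ over $\mathbb Q$. Send this basis to algebraically independent elements of $\mathbb Q_p$, with the image of $\tau(t)$ having absolute value greater than 1. This assignment extends to an embedding of $F$ into a finite extension $k$ of $\mathbb Q_p$.

Field embeddings preserve faithfulness and Zariski density. The element $\operatorname{Ad}\rho_t(\gamma)$ now has an eigenvalue of $p$-adic absolute value greater than 1, so the image is unbounded. ∎
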